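# Sharp Fourier decay of fractal measures on paraboloids and hyperboloids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a new weighted $L^2$ restriction estimate for hypersurfaces of nonzero curvature and arbitrary signature. For the sphere in $\mathbb R^d$, $d\ge3$, it improves the bounds of Mattila and Du–Zhang on the average Fourier decay of $\alpha$-dimensional measures for every $\alpha\in(\frac{d-1}2,d-1)$. It determines the exact decay rate for all $\alpha$ on the paraboloids in $\mathbb R^3$ and $\mathbb R^5$, and in a large range of $\alpha$ on every elliptic or hyperbolic paraboloid. It also determines the maximal dimension of divergence sets for the Schrödinger equation in the plane.

## 1. Introduction

Let $S\subset\mathbb R^d$ be a smooth compact hypersurface, possibly with boundary. Assume that at each point it has $m$ nonzero principal curvatures of one sign and $d-1-m\ge m$ of the other. The model is
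$$\mathbb H^{d-1}_m=\{(\xi,\ \xi_1^2+\dots+\xi_{d-1-m}^2-\xi_{d-m}^2-\dots-\xi_{d-1}^2):|\xi|\le1\},$$
which is the paraboloid when $m=0$. Let $\beta(\alpha,S)$ be the supremum of the $\beta$ for which
$$\int_S|\widehat\mu(R\xi)|^2\,d\sigma(\xi)\lesssim R^{-\beta}\,\|\mu\|\,\sup_{x,\rho}\frac{\mu(B(x,\rho))}{\rho^\alpha}$$
for all $R>1$ and all measures $\mu$ on the unit ball. The problem of finding $\beta$ goes back to Mattila [Mat].

### Previous results

One has $\beta=\alpha$ for $\alpha\le\frac{d-1}2$, and Wolff [W] solved the case $d=2$. For $m=0$ and $d\ge3$, the best known bound was
$$\beta(\alpha,S)\ge\max\Big\{\frac{d-1}2,\ \frac{(d-1)\alpha}d\Big\},\qquad \alpha\ge\frac{d-1}2.\tag{1.1}$$
The first term is Mattila's. The second is due to Du, Guth, Ou, Wang, Wilson and Zhang [D+] for $d=3$, and to Du and Zhang [DZ] in general. Du [Du] showed that (1.1) is sharp for the paraboloid when $\alpha\ge d-1$.

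For $m\ge1$, Barron, Erdoğan and Harris [BEH] proved that $\beta(\alpha,\mathbb H_m^{d-1})=\alpha-1$ when $\alpha\ge d-m$. They found $\beta$ for all $\alpha$ when $d-2m\le2$. When $d-2m\ge3$, their bounds leave a gap for $\frac{d-1}2<\alpha<d-m$.

To my knowledge these exponents have not been improved since. Kim [K] refined the dependence on the weight in [DZ]. Falconer's conjecture, which originally motivated the problem, was recently proved [O], but this does not determine $\beta$.

### New results

For $\frac{d-1}2\le\alpha\le d-m$, put
$$\Theta=\Theta_{d,m}(\alpha)=\min_{q=1,2,\dots}\ \max\Big\{\frac{2\alpha-d+1}{q+1},\ 1-\frac{d-m-\alpha}q\Big\}.$$

**Theorem 1.** *Let $\mu$ be supported in a ball of radius $R\ge1$, with $\mu(B(z,\rho))\le\rho^\alpha$ for all $z$ and all $\rho\ge1$. Then for every $\delta>0$,*
$$\int|\widehat{f\,d\sigma}|^2\,d\mu\le C_\delta R^{\Theta+\delta}\|f\|_{L^2(S)}^2 .$$
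*Consequently $\beta(\alpha,S)\ge\alpha-\Theta_{d,m}(\alpha)$.*

Taking $q=2$ and $q=d-1$ shows that this strictly improves (1.1) for all $d\ge3$ and $\frac{d-1}2<\alpha<d-1$.

**Theorem 2.** *Let $\frac{d-1}2\le\alpha\le d-m$. If $d-2m\in\{3,5\}$, or if $\alpha\ge\frac{2d-m}3$, then*
$$\beta(\alpha,\mathbb H_m^{d-1})=\alpha-\Theta_{d,m}(\alpha).$$

In particular, the upper bound $\alpha-\frac{\alpha-m}{d-2m}$ of [BEH] is the true value on $[d-m-1,d-m]$ for every signature. For the paraboloid in $\mathbb R^3$ the answer is now complete:
$$\beta(\alpha,\mathbb H^2_0)=\begin{cases}\alpha,&0<\alpha\le1,\\ (\alpha+2)/3,&1\le\alpha\le2\quad\text{(new)},\\ 2\alpha/3,&2\le\alpha\le3.\end{cases}$$

Next, let $s_N(\alpha)$ be the infimum of the $s$ such that, for all $f\in H^s(\mathbb R^N)$, we have $e^{it\Delta}f\to f$ as $t\to0$ outside an $\mathcal H^\alpha$-null set. This fractal form of Carleson's problem was introduced in [SS] and solved for $\alpha\le N/2$ in [BBCR].

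**Theorem 3.** *For $N/2\le\alpha\le N$,*
$$s_N(\alpha)\le\tfrac12\big(N-\alpha+\Theta_{N+1,0}(\alpha)\big),$$
*with equality when $N=2$ or $N=4$. In particular, for $\frac13<s\le\frac12$ the supremum of the dimensions of divergence sets of data in $H^s(\mathbb R^2)$ is $4-6s$.*

The previous upper bound for this dimension was $3-3s$ (see [DZ]).

I do not claim that Theorem 1 is sharp for the sphere, or for $\mathbb H^{d-1}_m$ outside the ranges stated.

### Method

From a hypothetical counterexample we extract a random point of the fractal and a random ray through it. An entropy argument shows that if the direction branches at scale $K^{-k}$ and the time branches at scale $K^{k+l}$, then the position is spread out at scale $K^l$. This reduces Theorem 1 to an additive problem about subspaces indexed by scales.

Several ideas come from elsewhere. Multiscale pruning of wave packets appears in [GLW] and in work of Liu cited there. Our extremal selection resembles the two-ends and broad–narrow reductions [BG]. Section 4 is inspired by the saturation arguments of Bourgain [Bo] and Hochman [H]. Lemma 6.1 is a vector-valued relative of a theorem of Mann [Man].

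The proof uses neither decoupling nor Kakeya estimates. Apart from standard analysis and information theory, it needs only the following result.

**Removal lemma** (Green [G]). *If $A_1,A_2,A_3\subset[-Cr,Cr]\cap\mathbb Z$ contain $o(r^2)$ solutions of $a_1+a_2=a_3$, then deleting $o(r)$ elements from each set destroys all solutions.*

## 2. Reduction to two propositions

Put $N=d-1$ and $e(x)=e^{2\pi ix}$. Write $\Pi_V$ for the orthogonal projection onto $V$. After a partition of unity and a rotation, we consider
$$Ef(x,t)=\int_U e(x\cdot\xi+t\phi(\xi))f(\xi)\,d\xi .$$
Here $\phi\in C_c^\infty(\mathbb R^N)$ is real and $U$ is a closed ball. On $U$, the form $\nabla^2\phi$ is nondegenerate and its totally isotropic subspaces have dimension at most $m$.

It suffices to prove
$$\sum_{p\in X}|Ef(p)|^2\le C_\delta R^{\Theta+\delta}\|f\|_2^2\tag{2.1}$$
for all $X\subset\mathbb Z^d\cap[0,R)^d$ satisfying
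$$|X\cap B(z,\rho)|\le C\rho^\alpha\log R\qquad(\rho\ge1).\tag{2.2}$$
Indeed, select each $p$ independently with probability a small constant times $\mu(p+[0,1)^d)$. By Chernoff's bound, (2.2) fails with probability at most $R^{-d}$. Taking expectations proves the estimate for $\sum_p\mu(p+[0,1)^d)\delta_p$. Expanding $e(z\cdot(\xi,\phi(\xi)))$ in a power series in $z\in[0,1)^d$ proves it for $\mu$. The bound on $\beta$ follows by rescaling, duality and Cauchy–Schwarz.

**Proposition 2.1.** *Suppose (2.1) fails. Then there are $\theta\in(\Theta,1)$ and a sequence of integers $r\to\infty$, each with a set $G\subset\{0,\dots,r-1\}$, subspaces $W_0,\dots,W_{r-1}\subset\mathbb R^N$ and a matrix $\Phi\in\nabla^2\phi(U)$, such that:*

**(A)** *$|G\cap[r-h,r)|\ge\theta h-o(r)$ for $0\le h\le r$.*

**(B)** *For each fixed integer $w\ge2$, all but $o(r^2)$ of the pairs $(k,l)$ with $k+l-w\in G$ satisfy $\|\Pi_{W_k}\Phi\Pi_{W_l}\|=o(1)$.*

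**(C)** *$(d-\alpha)h\le(1-\theta)r+\sum_{l<h}\dim W_l+o(r)$ for $0\le h\le r$.*

**Proposition 2.2.** *Suppose $0<\theta<1$ and (A), (B) hold. For each integer $q\ge1$ there is $z\in[0,\frac12]$ such that*
$$\liminf\frac1r\sum_{l<(1-z)r}\dim W_l\le z\big(m+(q-2)(1-\theta)\big)+\big(\tfrac12-z\big)\big(N-(q-1)\theta\big).$$

*Proof of Theorem 1.* Suppose (2.1) fails, and insert Proposition 2.2 in (C) with $h=(1-z)r$. The resulting inequality is affine in $z$, so it holds at $z=0$ or at $z=\frac12$. These two cases read
$$\theta\le\frac{2\alpha-d+1}{q+1},\qquad \theta\le1-\frac{d-m-\alpha}q .$$
Since $q$ is arbitrary, $\theta\le\Theta$, a contradiction. ∎

Sections 3–5 prove Proposition 2.1, and Section 6 proves Proposition 2.2.

## 3. A random chain of wave packets

### Parameters

We use a sequence of parameters $(\epsilon,K,M,B)$ with $\epsilon\to0$. Each of the integers $K,M,B$ is sufficiently large in terms of the parameters before it. The notation $o(\cdot)$ refers to this sequence, and implicit constants do not depend on it. Put
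$$\Delta=K^B,\qquad J=2MB,\qquad R=K^J=\Delta^{2M}.$$
The letters $n,k,l$ index powers of $K$, and $a,b,c$ index powers of $\Delta$. Entropies use logarithms to base $K$.

Suppose (2.1) fails. Rounding $R$ up to a power of $K^{2M}$ and cutting $U$ into small pieces costs a factor depending only on $K$ and $M$. So there are fixed $\Theta<\theta<\theta'$ such that, for every choice of $\epsilon,K,M$ and arbitrarily large $B$, some $X$ satisfying (2.2) has
$$\|E\|^2_{L^2(B(0,1/K))\to\ell^2(X)}\ge R^{\theta'}.$$
Here we have translated a point of $U$ to the origin. Put $\Phi=\nabla^2\phi(0)$ and $\omega=-\nabla\phi$.

### The graph

Fix a real $\psi\in C_c^\infty((-\frac12,\frac12)^N)$ with $\psi=1$ near $0$ and $\sum_{j\in\mathbb Z^N}\psi(\cdot-j/2)^2=1$. The *layer* $\mathcal N(c,k)$ consists of the *nodes*
$$(t,\eta,y)\in\big(\Delta^c\mathbb Z\cap[0,R)\big)\times\tfrac12K^{-k}\mathbb Z^N\times K^k\mathbb Z^N .$$
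To each node attach the function
$$\Psi(\xi)=K^{kN/2}\psi(K^k(\xi-\eta))\,e(-y\cdot\xi-t\phi(\xi)).$$
For fixed $t$ and $k$, these functions form a Parseval frame. At the node $(t,0,x)\in\mathcal N(0,0)$ we have $\langle f,\Psi\rangle=Ef(x,t)$.

Start at $\mathcal N(2M,MB)$. For $a=M-1,\dots,0$ in turn, perform

- one *time step* $\mathcal N(2a+2,k)\to\mathcal N(2a,k)$, with $k=(a+1)B$;
- the *frequency steps* $\mathcal N(2a,k+1)\to\mathcal N(2a,k)$, for $k=(a+1)B-1,\dots,aB$.

Each step computes the new coefficients by $\langle f,\Psi\rangle=\sum\langle f,\Psi'\rangle\langle\Psi',\Psi\rangle$. The sum is over source nodes $(t',\eta',y')$ whose time $t'$ is $t$ rounded down to the source lattice.

Split the matrix $\langle\Psi',\Psi\rangle$ according to *offsets* $o,o'\in\mathbb Z^N$, defined by
$$\begin{aligned}\text{time step:}\quad&\eta=\eta'+\tfrac12K^{-k}o,&&y'=[y-(t-t')\omega(\eta)]+K^ko';\\ \text{frequency step:}\quad&\eta=[\eta']+\tfrac12K^{-k}o,&&y'=[y]+K^{k+1}o'.\end{aligned}$$
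Brackets round down to the lattice containing the left side. Only $o=O(1)$ occurs. Normalize each piece by multiplying it by $(1+|o'|)^{N+1}$.

In a time step $|t-t'|\le K^{2k}$, so integration by parts shows that the normalized entries are $O(1)$. With the offsets fixed, each target has one source, and each source has at most one target for each $t$.

In a frequency step with fixed offsets, the matrix is block diagonal, with blocks indexed by $Q=(t,\eta,y')$. The columns and rows of a block are indexed by *digits* $i,j\in\{0,\dots,K-1\}^N$, where
$$\eta'=[\eta']+\tfrac12K^{-k-1}i,\qquad y=[y]+K^kj.$$

**Lemma 3.1.** *Restrict a normalized block to columns $i$ within distance $\varrho$ of a translate of a subspace $V$, and to a set of rows on which $j\mapsto\lfloor\Pi_Vj\rfloor$ is at most $\nu$-to-one. Its squared norm is then at most $C_\varrho\,\nu K^{\dim V-N}$.*

*Proof.* Up to unimodular row and column factors, the entries before normalization are
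$$K^{-N/2}e\Big(\frac{i\cdot j}{2K}\Big)\chi\Big(\frac i{2K}-\frac o2,\frac jK-o'\Big),\qquad\chi(u,v)=\int\psi(\zeta)\psi(u+\zeta/K)e(v\cdot\zeta)\,d\zeta .$$
All derivatives of $\chi$ decay rapidly in $v$, uniformly in $K$. Expanding $\chi$ locally in a Fourier series reduces us to the matrix $K^{-N/2}e(i\cdot j/2K)$.

Majorize the column set by $C_\varrho$ times a Gaussian of width $K$ along $V$ and width $1$ along $V^\perp$. By Poisson summation, the resulting Gram matrix of the rows has $(j,j')$ entry at most
$$C_\varrho K^{\dim V-N}\sum_{p\in\mathbb Z^N}e^{-|p|^2/C}\,e^{-|\Pi_V(j-j'-2Kp)|^2/C}$$
in modulus. Schur's test finishes the proof. ∎

There are at most $J$ steps. By the triangle inequality, we can fix the offsets in all steps so that the product $T$ of the normalized matrices satisfies
$$\|T\|^2\ge C^{-J}R^{\theta'}=R^{\theta'-o(1)}.$$
Here we restrict the first layer to $|\eta|\le2/K$, and the last layer to the nodes $(t,0,x)$ with $(x,t)\in X$.

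A path through all the layers is determined by its endpoint $(x,t)$ and its initial frequency $\xi$. Hence there are $R^{O(1)}$ paths. For a path, define:

- $t_c=\Delta^c\lfloor t/\Delta^c\rfloor$, and $y_c=x-(t-t_c)\omega(\xi)$, the position of the ray at time $t_c$;
- $\xi_k$, the frequency after frequency step $k$, with $\xi_k=\xi$ for $k\ge MB$;
- $Q_k,\mathbf i_k,\mathbf j_k$, the block and the digits used in that step;
- $\mathcal T_a$, the node in $\mathcal N(2a,aB)$;
- $\mathbf d_n$, the coefficient of $K^n$ in the base $K$ expansion of $t$;
- $P_n=(\mathcal T_{\lfloor n/2B\rfloor+1},\lfloor t/K^{n+1}\rfloor)$.

Then $\xi_k$ is a function of $\xi_{k+1}$, and $|\xi-\xi_k|\lesssim K^{-k}$. Rounding errors sum geometrically, so the node of the path in $\mathcal N(c,k)$ has position $y_c+\mathrm{const}+O(K^k)$. Here "const" is the same for all paths. In particular, with $a=\lfloor k/B\rfloor$,
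$$\xi=\xi_k+\tfrac12K^{-k-1}\mathbf i_k+\mathrm{const}+O(K^{-k-1}),\tag{3.1}$$
$$y_{2a}=K^k\mathbf j_k+(\text{a function of }Q_k)+O(K^k).\tag{3.2}$$

### An extremal subgraph

Choose a subset of each layer. Let $\Omega\ne\emptyset$ be the set of paths using only chosen nodes, and let $T_\Omega$ be the corresponding restricted product. A *labelling* of $\Omega$ consists of the following data, for $0\le n<J$ and $0\le k<J/2$.

1. An integer $\tau_n\le K$ such that, on $\Omega$, the digit $\mathbf d_n$ takes at most $\tau_n$ values for each value of $P_n$.
2. A subspace $V_k$ from a fixed finite $\epsilon$-net of the subspaces of $\mathbb R^N$, and for each block $Q$ of step $k$ a subspace $V(Q)$ with $\|\Pi_{V(Q)}-\Pi_{V_k}\|\le\epsilon$. On the paths of $\Omega$ through $Q$, the digits $\mathbf i_k$ must lie within $\varrho_k=\epsilon^{-2(N-\dim V_k)}$ of one translate of $V(Q)$.
3. An integer $\nu_k\le K^N$ such that, on $\Omega$, the digit $\mathbf j_k$ takes at most $\nu_k$ values for each value of $Q_k^*=(Q_k,\lfloor\Pi_{V(Q_k)}\mathbf j_k\rfloor)$.

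The full graph has a trivial labelling. Choose a labelled $\Omega$ maximizing
$$\|T_\Omega\|\Big(|\Omega|\prod_n\tau_n\prod_k\nu_kK^{(N+1)\dim V_k}\Big)^{-\epsilon}.\tag{3.3}$$
The bracket lies between $1$ and $R^{O(1)}$, so $\|T_\Omega\|^2\ge R^{\theta'-o(1)}$. From now on the path is uniformly distributed in $\Omega$.

**Lemma 3.2.** *Each of the following events has probability at most $\epsilon$.*

(a) *$\mathbf d_n$ lies in a set of size at most $K^{-\epsilon}\tau_n$, chosen as a function of $P_n$.*

(b) *$\mathbf j_k$ lies in a set of size at most $K^{-\epsilon}\nu_k$, chosen as a function of $Q_k^*$.*

(c) *$\mathbf i_k$ lies within $\epsilon^{-2}\varrho_k$ of an affine plane of dimension $\dim V_k-1\geq 0$, chosen as a function of $Q_k$.*

*Proof.* Each event $\mathcal E$ is determined by the node in a single layer. So $\mathcal E$ and its complement define subgraphs whose operators sum to $T_\Omega$.

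In (a) and (b), we can relabel $\mathcal E$ so that the product of the labels in (3.3) drops by a factor $K^\epsilon$. In (c), split $\mathcal E$ into $C_\epsilon$ parts according to the net element nearest to the direction of the plane. On each part, lower $\dim V_k$ by one and reset $\nu_k=K^N$. The product drops by a factor at least $K$.

Maximality and the triangle inequality now give
$$1\le C_\epsilon K^{-\epsilon^2}+(1-\mathbb P(\mathcal E))^\epsilon.$$
For large $K$ this forces $\mathbb P(\mathcal E)\le\epsilon$. ∎

Put $\sigma_n=\log_K\tau_n$ and $\lambda_k=N-\dim V_k-\log_K\nu_k$. Maximality makes $\nu_k$ as small as possible, so $\lambda_k\ge-o(1)$. Applying (a) and (b) to the most probable digits gives
$$H(\mathbf d_n\mid P_n)\ge\sigma_n-o(1),\qquad H(\mathbf j_k\mid Q_k^*)\ge N-\dim V_k-\lambda_k-o(1).\tag{3.4}$$

Discard the nodes that lie on no path of $\Omega$. A time step then has squared norm at most $C$ times the product of its $\tau_n$. Together with Lemma 3.1, this yields
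$$\sum_{n<J}\sigma_n-\sum_{k<J/2}\lambda_k\ge(\theta'-o(1))J .$$
Choose $r\in2B\mathbb Z\cap[0,J]$ maximizing $\sum_{n<r}\sigma_n-\sum_{k<r/2}\lambda_k-\theta r$. The maximum is $\gtrsim J$. Hence $\theta<1$, $r\gtrsim J$, and
$$\sum_{n<r}\sigma_n-\sum_{k<r/2}\lambda_k\ge\theta r.\tag{3.5}$$
Maximality also gives $\sum_{r-h\le n<r}\sigma_n\ge\theta h-o(r)$. Therefore (A) holds for
$$G=\{n<r:\sigma_n\ge2\epsilon\}.$$

## 4. Branching forces translation invariance

Write $Y\succ Y'$ if $Y$ determines $Y'$ up to $O(1)$ choices, and $Y\sim Y'$ if this holds in both directions. For nonnegative integers with $c\le a+b$, define
$$\mathcal R(c,a,b)=(t_c,\ \xi_{aB},\ \lfloor y_c/\Delta^b\rfloor),\qquad\mathcal R_{a,b}=\mathcal R(a+b,a,b).$$
This records a box of length $\Delta^c$ and width $\Delta^b$, together with the direction to accuracy $\Delta^{-a}$. The identity
$$y_{c'}=y_c-(t_c-t_{c'})\,\omega(\xi)\tag{4.1}$$
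and the description of the nodes above give the following relations, which we use freely.

- $\mathcal R(c,a,b)\succ\mathcal R(c',a',b')$ if $c\le c'$, $a\ge a'$ and $b\le b'$.
- $\mathcal R(c,a,b)\sim(t_c,\mathcal R(c',a,b))$ if $c\le c'\le a+b$.
- $\mathcal T_a\sim\mathcal R_{a,a}$, and $Q_k\succ\mathcal R(2a,a,a+1)$ for $a=\lfloor k/B\rfloor$.
- $\mathcal R_{0,b}\sim$ the lattice cube of side $\Delta^b$ containing $(x,t)$.

Let $Z$ be an independent standard Gaussian vector in $\mathbb R^N$. Given $(k,l)$, put $a=\lfloor k/B\rfloor$, $b=\lfloor l/B\rfloor$ and $c=a+b-1$. Call $(k,l)$ *good* if
$$1\le a\le b-10,\qquad a+b\le r/B-2,\tag{4.2}$$
and if, for every $s\in[K^l,K^{l+1}]$ and every unit $v\in V_k$, the conditional density $F$ of $y_c+sZ$ given $(t_c,\xi_{(a-1)B})$ satisfies
$$\mathbb E\,\|s\,\partial_{\Phi v}F\|_1\le C_0\epsilon.\tag{4.3}$$
Here $C_0$ is a large constant.

**Lemma 4.1.** *For each fixed $w\ge2$, all but $o(r^2)$ of the pairs $k\le l$ with $k+l-w\in G$ are good.*

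*Proof.* Only $O(rB)=o(r^2)$ of these pairs violate (4.2), so assume (4.2).

**Step 1: near independence.** Put
$$\mathcal F=\mathcal R_{a,b+2},\qquad\mathcal L=\mathcal R_{a+3,b-1},\qquad\mathcal P=(\mathcal F,\mathcal R_{a,b-1}).$$
One should think of $\mathcal L$ as a line and $\mathcal P$ as a point inside the box $\mathcal F$. Note that $\mathcal L$ determines $\mathcal F$. Let
$$D_{a,b}=I(t_c;\mathcal L\mid\mathcal F)+I(\xi_{(a+3)B};\mathcal P\mid\mathcal F).$$
The first term equals $H(t_c\mid\mathcal R_{a,b+2})-H(t_c\mid\mathcal R_{a+3,b-1})$, which telescopes along $(a,b)\mapsto(a+3,b-3)$. Up to $O(1)$, the second equals
$$H(\xi_{(a+3)B}\mid\mathcal R_{a,b+2})-H(\xi_{(a+3)B}\mid\mathcal R_{a,b-1}),$$
which telescopes along $(a,b)\mapsto(a,b-3)$. All four entropies are $O(B)$. Hence $\sum_{a,b}D_{a,b}=O(MB)$.

For $cB\le n<(c+3)B$, take a second path that is a conditionally independent copy of the first given $(\mathcal L,\lfloor t/K^{n+1}\rfloor)$. Mark its variables with primes, and set
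$$I_{n,k}=I(\mathbf i_k;\mathcal P,t_c'\mid\mathcal F,\xi_k).$$
Conditional independence gives
$$I(\mathcal L;t_c'\mid\mathcal P)\le I(\mathcal L;t_c'\mid\mathcal F,\lfloor t/K^{n+1}\rfloor)\le I(\mathcal L;t_c\mid\mathcal F).$$
So the chain rule yields $\sum_{aB\le k<(a+1)B}I_{n,k}\le D_{a,b}$. Summing over $a,b,n$ gives a total of $O(MB^2)=O(r^2/M)$. Thus all but $O(r^2M^{-1/2})$ pairs $(k,l)$ satisfy
$$I_{n,k}\le M^{-1/2},\qquad\text{where }n=k+l-w.\tag{4.4}$$
Fix such a pair with $n\in G$, and fix $s$ and $v$. We prove (4.3).

**Step 2: the two times are separated.** The index $a^*=\lfloor n/2B\rfloor+1$ satisfies $a+5\le a^*\le b-3$. So (4.1) shows that $P_n\succ\mathcal L$. Since $\tau_n\ge K^{2\epsilon}$, Lemma 3.2(a) shows that the best guess for $\mathbf d_n$ given $(\mathcal L,\lfloor t/K^{n+1}\rfloor)$ succeeds with probability at most $\epsilon$. Hence, with probability at least $1-3\epsilon$,
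$$K^n\le|t_c'-t_c|\le K^{n+1}.\tag{4.5}$$

Put $\mathcal G=(\mathcal F,\xi_k,t_c,t_c')$ and $h=\frac12K^{-k-1}(t_c'-t_c)$. On the event (4.5),
$$\tfrac12K^{-w-2}\le|h|/s\le K^{-2}.$$
The two paths share $\mathcal L$, so $y_c'-y_c=(t_c'-t_c)\omega(\xi)+O(\Delta^{b-1})$. Also $\nabla^2\phi=\Phi+O(1/K)$ on the segment from $\xi_k$ to $\xi$. By (3.1), on the event (4.5),
$$y_c'-y_c=g-h\Phi\mathbf i_k+O(|h|),\tag{4.6}$$
where $g$ is a function of $\mathcal G$.

**Step 3: almost periods.** Let $F,F'$ now be the densities of $y_c+sZ$ and $y_c'+sZ$ given $\mathcal G$. Let $F_i,F_i'$ be the densities given also $\mathbf i_k=i$. The variable $\mathcal P$ determines $y_c$ to within $O(s/\Delta)$. So (4.4), Pinsker's inequality and the symmetry between the two paths give
$$\mathbb E\big(\|F_{\mathbf i_k}-F\|_1+\|F'_{\mathbf i_k}-F'\|_1\big)\lesssim(M^{-1/2}\ln K)^{1/2}+\Delta^{-1}\le\epsilon K^{-w-2}.$$
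Given $\mathcal G$, call $i$ *typical* if $\|F_i-F\|_1+\|F_i'-F'\|_1\le K^{-w-2}$. Then $\mathbf i_k$ is typical with probability $1-O(\epsilon)$.

Assume (4.5). For typical $i$, (4.6) gives $\|F'-F(\cdot-g+h\Phi i)\|_1\lesssim|h|/s$. So for typical $i,i'$,
$$\|F(\cdot+h\Phi(i-i'))-F\|_1\lesssim|h|/s.$$
The second order Taylor remainder on the left is $O((hK/s)^2)=O(|h|/s)$. Therefore the seminorm $\|u\|_*=s\|\partial_{\Phi u}F\|_1$, which depends only on $\mathcal G$, satisfies
$$\|i-i'\|_*\le C\quad\text{for all typical }i,i'.\tag{4.7}$$
We also always have $\|u\|_*\le C|u|$.

**Step 4: the almost periods fill $V_k$.** Call a set $\{i:|\ell\cdot i-z|\le C\}$ a *slab* if $|\ell|\le C$ and $\ell\cdot v\ge(C+1)\epsilon$. If (4.5) holds and $\|v\|_*\ge(C+1)\epsilon$, then (4.7) and the Hahn–Banach theorem put all typical digits in a slab that depends only on $\mathcal G$.

For a slab and any block $Q$ we have $|\Pi_{V(Q)}\ell|\ge\epsilon$. So the digits allowed in $Q$ that lie in the slab are within $O(\varrho_k/\epsilon)$ of an affine plane of dimension $\dim V_k-1$. Since $Q_k\succ(\mathcal F,\xi_k)$, Lemma 3.2(c) shows that a slab depending on $(\mathcal F,\xi_k)$ contains $\mathbf i_k$ with probability $O(\epsilon)$.

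By (4.4) and Pinsker's inequality, the laws of $\mathbf i_k$ given $\mathcal G$ and given $(\mathcal F,\xi_k)$ are on average $\epsilon$-close in total variation. The same probability bound therefore holds for slabs depending on $\mathcal G$.

It follows that $\|v\|_*\ge(C+1)\epsilon$ with probability $O(\epsilon)$, and so $\mathbb E\|v\|_*=O(\epsilon)$. Since $\mathcal G$ determines $(t_c,\xi_{(a-1)B})$, convexity of the $L^1$ norm gives (4.3). ∎

### The subspaces $W_l$

For each $l<r$ we build a list of unit vectors. Start with an orthonormal basis of $V_l^\perp$ if $l<r/2$, and with the empty list otherwise. Call these the *initial* vectors.

As long as there are a good pair $(k,l)$ and a unit vector of $\Phi V_k$ at distance at least $\epsilon^{1/(3N)}$ from the span of the list, append that vector. Call these the *added* vectors.

Let $W_l$ be the orthogonal complement of the final list. If $(k,l)$ is good, then $W_k\subset V_k$ and $\|\Pi_{W_l}\Phi\Pi_{V_k}\|\lesssim\epsilon^{1/(3N)}$. Lemma 4.1 and the symmetry of $\Phi$ now give (B).

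Complete the list by an orthonormal basis of $W_l$, and let $A_l$ be the matrix with these columns. Then $|\det A_l|\ge\epsilon^{1/3}$, so $\|A_l^{-1}\|\lesssim\epsilon^{-1/3}$.

## 5. The entropy count

### Gaussian observations

Let $Y\in\mathbb R^N$ and $\mathcal F$ be finitely valued random variables. Write $A\preceq A'$ if $AA^T\le A'A'^T$. For invertible $A\preceq A'$, put
$$\mathcal I(A)=I(Y;Y+AZ\mid\mathcal F),\qquad\mathcal I(A,A')=\mathcal I(A)-\mathcal I(A').$$
Adding a function of $\mathcal F$ to $Y$ changes nothing. We use four standard facts.

**(G1)** $\mathcal I(s\,\mathrm{Id})=H(\lfloor Y/s\rfloor\mid\mathcal F)+O(1/\ln K)$.

**(G2)** $0\le\mathcal I(A,A')\le\log_K|\det A'/\det A|$, and refining $\mathcal F$ does not increase $\mathcal I(A,A')$.

**(G3)** If $A\succeq s\,\mathrm{Id}$, then perturbing $Y$ pointwise by at most $\delta$ changes $\mathcal I(A)$ by $O(\delta/s)$.

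**(G4)** If $A(u)$ is $A$ with its $i$-th column multiplied by $u$, then
$$\mathcal I(A,A(2))=\frac1{\ln K}\int_1^2\mathbb E\operatorname{Var}(Z_i\mid Y+A(u)Z,\mathcal F)\,\frac{du}u.$$

The last part of (G2) is data processing: on refining to $\mathcal F'$, the decrease equals $I(\mathcal F';Y+AZ\mid\mathcal F)-I(\mathcal F';Y+A'Z\mid\mathcal F)$. For the other facts, let $F$ be the conditional density of $Y+AZ$. Then
$$\mathbb E[Z\mid Y+AZ,\mathcal F]=-A^T\nabla F/F.\tag{5.1}$$
Along a linear perturbation of $Y$, the differential entropy (in nats) has derivative $-\mathbb E[\dot Y\cdot\nabla F/F]$, which gives (G3). Fact (G4) is de Bruijn's identity in the form given in [GSV].

Write $\mathcal I_{c,a}$ for $\mathcal I$ with $Y=y_c$ and $\mathcal F=(t_c,\xi_{aB})$. For each $l<r$, form the chain
$$K^l\,\mathrm{Id}\preceq\epsilon^{-1}K^lA_l\preceq\dots\preceq2^p\epsilon^{-1}K^lA_l\preceq K^{l+1}\,\mathrm{Id},\qquad p=\lfloor\log_2(\epsilon^2K)\rfloor.$$
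Its middle part consists of $p$ rounds, each of which doubles the $N$ columns one at a time. A consecutive pair in this chain is a *link of level $l$*.

Put $a_b=\min(b,r/B-b)$, and redefine $\lambda_l=0$ for $l\ge r/2$.

**Lemma 5.1.** *For $l<r$ and $b=\lfloor l/B\rfloor$,*
$$\sum_{\mathsf e\text{ of level }l}\ \max_{0\le a\le a_b}\mathcal I_{a+b,a}(\mathsf e)\ge N-\dim W_l-\lambda_l-o(1).$$

*Proof.* First let column $i$ be an added vector, coming from a good pair $(k,l)$. Take $a=\lfloor k/B\rfloor-1$. Along a link that doubles this column, all columns have comparable length $s'$. The noise matrix is therefore $\succeq s\,\mathrm{Id}$ for some $s\asymp\epsilon^{1/3}s'$ in $[K^l,K^{l+1}]$.

Further convolution does not increase $L^1$ norms. So (4.3) and (5.1) show that the conditional mean of $Z_i$ has $L^1$ norm $O(\epsilon^{2/3})$. Its $L^4$ norm is bounded, so its $L^2$ norm is $o(1)$. By (G4), the $p$ links of this column contribute $1-o(1)$.

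It remains to treat the initial vectors, when $l<r/2$. Take $a=b$ and refine the conditioning to $Q_l^*$. By (G2), this can only lower each term. By (G1), (3.2) and (3.4), the sum over all links of level $l$ is then at least $N-\dim V_l-\lambda_l-o(1)$. We claim that all but $o(1)$ of this sum comes from the initial columns.

The two end links contribute $o(1)$ by (G2). Suppose column $i$ is not initial. Then the $i$-th row $\ell$ of $A_l^{-1}$ lies in $V_l$, and $\ell'=\Pi_{V(Q_l)}\ell$ satisfies $|\ell'-\ell|\lesssim\epsilon^{2/3}$. By (3.2), $Q_l^*$ determines $\ell'\cdot y_{2b}$ to within $O(\epsilon^{-1/3}K^l)$. Moreover,
$$\ell'\cdot A(u)Z=s'\big(Z_i+O(\epsilon^{2/3}|Z|)\big),$$
where $s'\ge K^l/\epsilon$ is the length of column $i$. Hence the variance in (G4) is $O(\epsilon^{4/3})$, which proves the claim.

Adding the contributions of the initial and the added columns proves the lemma. ∎

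### Proof of (C)

Fix $b<r/B$ and consider the links $\mathsf e$ of levels $bB\le l<(b+1)B$. Let $1\le a\le a_b$ and $c=a+b$. By (4.1), $y_c-y_{c-1}$ is a function of $(t_{c-1},\xi_{aB})$ up to an error $O(\Delta^b)$. So (G2) and (G3) give
$$\mathcal I_{c-1,a}(\mathsf e)\le\mathcal I_{c-1,a-1}(\mathsf e),\qquad\mathcal I_{c-1,a}(\mathsf e)\le\mathcal I_{c,a}(\mathsf e)+\delta_{\mathsf e}.$$
The errors decay geometrically along the chain, so $\sum_{\mathsf e}\delta_{\mathsf e}=O(1)$. By induction on $a$,
$$\max_{0\le a\le a_b}\mathcal I_{a+b,a}(\mathsf e)\le\mathcal I_{b,0}(\mathsf e)+\sum_{a=1}^{a_b}\big[\mathcal I_{a+b,a}(\mathsf e)-\mathcal I_{a+b-1,a}(\mathsf e)+\delta_{\mathsf e}\big],\tag{5.2}$$
because every bracket is nonnegative.

Put $S(a,b)=H(t_{a+b-1}\mid\mathcal R_{a,b})\in[0,B]$. By (G1), for any $c\le a+b$,
$$\sum_{\mathsf e}\mathcal I_{c,a}(\mathsf e)=H(\mathcal R(c,a,b))-H(\mathcal R(c,a,b+1))+O(1).$$
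So the first term on the right of (5.2) sums over $\mathsf e$ to
$$H(\mathcal R_{0,b})-H(\mathcal R_{0,b+1})-S(0,b+1)+O(1).$$
With $c=a+b$, the bracket with index $a$ sums to
$$H(t_{c-1}\mid\mathcal R(c,a,b+1))-S(a,b)+O(1)\le S(a-1,b+1)-S(a,b)+O(1).$$

Now sum over $b<b_0$, where $b_0\le r/B$, and put $h=b_0B$. The differences $S(a-1,b+1)-S(a,b)$ are all at least $-O(1)$. We may therefore extend their sum to all $1\le a\le b$ with $a+b\le r/B$, where it telescopes. By (2.2),
$$H(\mathcal R_{0,0})-H(\mathcal R_{0,b_0})\le\alpha h+o(r).$$
The accumulated errors are $O(M^2)=o(r)$. With Lemma 5.1, we obtain
$$\sum_{l<h}(N-\dim W_l-\lambda_l)\le\alpha h+\sum_{c=b_0+1}^{r/B}S(0,c)-\sum_{c=1}^{r/B}S(\lfloor c/2\rfloor,\lceil c/2\rceil)+o(r).$$
The first sum on the right is at most $r-h$. For the second,
$$S(a+1,a+1)+S(a,a+1)+O(1)\ge H(t_{2a}\mid\mathcal T_{a+1})=\sum_{n=2aB}^{2(a+1)B-1}H(\mathbf d_n\mid P_n).$$
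By (3.4), the second sum is thus at least $\sum_{n<r}\sigma_n-o(r)$. Now (3.5) and $\lambda_l\ge-o(1)$ give (C) when $B$ divides $h$. Since $B=o(r)$, (C) holds for all $h$. This proves Proposition 2.1. ∎

## 6. Orthogonal families of subspaces

This section uses only (A) and (B), and its notation is independent of Sections 3–5.

Consider a chain $\mathcal M_0\to\mathcal M_1\to\dots\to\mathcal M_n$ of linear maps between finite-dimensional real vector spaces. For $v\in\mathcal M_s$ and $w\in\mathcal M_{s'}^*$, let $\langle v,w\rangle$ be the value of $w$ on the image of $v$ if $s\le s'$, and $0$ otherwise.

Let $\mathcal V_s\subset\mathcal M_s$ and $\mathcal W_s\subset\mathcal M_s^*$ be random subspaces, each defined on its own probability space. An *element* is a vector in some value of some $\mathcal V_s$. A *coelement* is a vector in some value of some $\mathcal W_s$. Values of probability zero are included.

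**Lemma 6.1.** *Let $L>0$ and $\gamma(0),\dots,\gamma(n)\in[0,1]$. Assume:*

(i) *Each $\mathcal M_s$ is spanned by images of elements, and no nonzero vector is annihilated by all coelements.*

(ii) *For every $h\le n$, $\ \sum_{i\le h}\gamma(i)+\mathbf 1\{\max_{i\le h}\gamma(i)=1\}\le L(h+1)$.*

(iii) *Suppose $s\le s'$ and $\gamma(s'-s)<1$. If $\mathcal A,\mathcal B$ are nonempty events such that no value of $\mathcal W_{s'}$ on $\mathcal B$ annihilates a value of $\mathcal V_s$ on $\mathcal A$, then $\mathbb P(\mathcal A)+\mathbb P(\mathcal B)\le\gamma(s'-s)$.*

*Then*
$$\sum_s(\mathbb E\dim\mathcal V_s+\mathbb E\dim\mathcal W_s)\le L\sum_s\dim\mathcal M_s.$$

*Proof.* We induct on $\sum_s\dim\mathcal M_s$, which we may assume is positive.

*Case 1: some nonzero coelement annihilates some nonzero element $v$.* Let $S'_s\subset\mathcal M_s$ consist of the vectors annihilated by every coelement that annihilates $v$. Let $S_s$ be spanned by the images of the elements lying in $S'$. Both are subchains, and $0\ne S\subset S'\ne\mathcal M$.

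By definition, $\mathcal V_s\cap S_s=\mathcal V_s\cap S'_s$. A coelement vanishing on $S$ annihilates $v$, and hence vanishes on $S'$. So $\mathcal W_s\cap S_s^\perp=\mathcal W_s\cap S_s'^\perp$.

Equip the chain $S$ with $\mathcal V_s\cap S_s$ and $\mathcal W_s|_{S_s}$. Equip the chain $\mathcal M/S'$ with the image of $\mathcal V_s$ and with $\mathcal W_s\cap S_s'^\perp$. Both systems satisfy (i)–(iii) and have smaller total dimension. By the two identities above, their left sides add up to the original left side. The induction hypothesis finishes this case.

*Case 2: every nonzero element pairs nontrivially with every nonzero coelement.* Then all $\mathcal V_s$ and $\mathcal W_s$ have dimension at most one. Let $\mathsf A$ and $\mathsf B$ be the sets of $s$ for which $\mathcal V_s$ and $\mathcal W_s$, respectively, are not identically zero. By (i) both are nonempty, and $\max\mathsf A\le\min\mathsf B$.

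Put $s_0=\min\mathsf A$, $s_1=\min\mathsf B$ and $h=\max\mathsf B-s_0$. Then $\mathcal M_s\ne0$ for $s_0\le s\le s_0+h$.

Consider the pairs $(s,s_1)$ with $s\in\mathsf A$, and the pairs $(s_0,s')$ with $s'\in\mathsf B$. Distinct pairs have distinct gaps in $[0,h]$. By (iii), or trivially when $\gamma=1$,
$$\mathbb P(\mathcal V_s\ne0)\le\gamma(s_1-s),\qquad\mathbb P(\mathcal W_{s'}\ne0)\le\gamma(s'-s_0).$$
For the common pair $(s_0,s_1)$, the sum of the two probabilities is at most $\gamma(s_1-s_0)+\mathbf 1\{\gamma(s_1-s_0)=1\}$. By (ii), the total is at most $L(h+1)$. ∎

### Proof of Proposition 2.2

Pass to a subsequence along which $\Phi$ converges. In this proof, "orthogonal" and $\perp$ refer to the limit form. Let $\mathrm{Gr}$ be the compact space of all subspaces of $\mathbb R^N$. We may also assume the weak convergence
$$\frac1r\sum_l\delta_{(l/r,W_l)}\to ds\,d\mu_s(W),\qquad\frac1r\sum_{n\in G}\delta_{n/r}\to g(s)\,ds.$$
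Here each $\mu_s$ is a probability measure on $\mathrm{Gr}$, and $0\le g\le1$. By (A), $\int_{1-h}^1g\ge\theta h$ for $0\le h\le1$.

**Step 1: a local inequality.** *There is a set $\Lambda\subset(0,1)$ of full measure with the following property. Let $s,s',s+s'\in\Lambda$ and $g(s+s')>0$. Let $\mathcal A\subset\operatorname{supp}\mu_s$ and $\mathcal B\subset\operatorname{supp}\mu_{s'}$ be nonempty Borel sets such that $\mathcal A\times\mathcal B$ contains no orthogonal pair. Then*
$$\mu_s(\mathcal A)+\mu_{s'}(\mathcal B)\le1-g(s+s').\tag{6.1}$$

Fix a countable base of $\mathrm{Gr}$ that is closed under finite unions. Let $\Lambda$ consist of the common Lebesgue points of $g$ and of the functions $s\mapsto\mu_s(O)$, for $O$ in the base. By inner regularity and compactness, we may replace $\mathcal A,\mathcal B$ by members of the base whose closures contain no orthogonal pair. They meet the supports, so they have positive measure.

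Put $\mathsf A=\{k:W_k\in\mathcal A\}$ and $\mathsf B=\{l:W_l\in\mathcal B\}$. Fix a small $\delta>0$ and an integer $P\ge1/\delta$. By (B) and the removal lemma, after deleting $o(r)$ elements from each of $\mathsf A,\mathsf B,G$ we have
$$(\mathsf A+\mathsf B)\cap(G+\{2,\dots,P+2\})=\emptyset.\tag{6.2}$$

Take $\lambda$ small and then $r$ large. Every interval $I$ within $10\lambda r$ of $sr$ then satisfies
$$|\mathsf A\cap I|\ge\mu_s(\mathcal A)|I|-\delta^2\lambda r.$$
The analogous bounds hold for $\mathsf B$ near $s'r$, and for $G$ near $(s+s')r$ with density $g_0=g(s+s')$.

Choose $n\in[(s+s'-3\lambda)r,(s+s')r]$ maximizing $|G\cap[0,n]|-(g_0-\delta)n$. The density bound puts $n$ within $\delta\lambda r+1$ of the right endpoint. Hence
$$|G\cap(n-h,n]|\ge(g_0-\delta)h\qquad\text{for integers }0\le h\le2\lambda r.$$
Let $\gamma(i)=0$ if $n+P+2-i\in G+\{2,\dots,P+2\}$, and $\gamma(i)=1$ otherwise. Put $L_0=1-g_0+\delta$. Then $\gamma(i)=0$ for $i\le P$, and for $P\le h\le\lambda r$,
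$$\sum_{i\le h}\gamma(i)\le L_0(h+1-P)\le L_0(h+1)-1.$$
This is (ii).

Let $\mathsf B^*=n+P+2-\mathsf B$. Choose a subinterval of $[sr,(s+\lambda)r]$ of length at least $\lambda r/2$ that starts in $\mathsf A$ and ends in $\mathsf B^*$. On it, take $\mathcal M_k=\mathbb R$ with identity maps. Let $\mathcal V_k$ be nonzero exactly for $k\in\mathsf A$, and $\mathcal W_k$ exactly for $k\in\mathsf B^*$.

Condition (i) is clear, and (iii) follows from (6.2). Lemma 6.1 gives $\mu_s(\mathcal A)+\mu_{s'}(\mathcal B)\le L_0+O(\delta^2)$. Letting $\delta\to0$ proves (6.1).

**Step 2: sampling.** Let $f(s)=\int\dim W\,d\mu_s$. Fix $0<\delta<\theta/2$ and an integer $P\ge1/\delta$. For large $n$ and $u\in(0,\frac12)$, put
$$\mu^i=\mu_{(i+u)/n},\qquad g_i=g((i+2u)/n),\qquad\tilde g_i=\min(g_i,\dots,g_{i+P}),$$
with $g=0$ outside $[0,1]$. Translation is continuous in $L^1$. So we can choose $u=u(n)$ such that all sample points in $(0,1)$ lie in $\Lambda$, and such that the step functions with values $f((i+u)/n)$ and $\tilde g_i$ converge in $L^1$ to $f$ and $g$.

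Choose $n_0$ maximizing $\sum_{i\le n_0}(\tilde g_i-\theta+\delta)$. The function $x\mapsto\int_0^x(g-\theta+\delta)$ has its unique maximum at $1$, so $n_0/n\to1$. Every final segment of $\tilde g_0,\dots,\tilde g_{n_0}$ has average at least $\theta-\delta$. In particular $g_{n_0},\dots,g_{n_0+P}\ge\theta-\delta$.

Put $n_1=n_0+P$ and $\gamma(i)=1-g_{n_1-i}$. Then $\sum_{i\le h}\gamma(i)\le(1-\theta+\delta)(h+1)$, and $\gamma(i)<1$ for $i\le P$. So (ii) holds with $L=1-\theta+2\delta<1$.

**Step 3: using the signature.** For $0\le s\le n_1$, write $\bar s=n_1-s$. Let $F_s$ be the span of all subspaces in the supports of $\mu^0,\dots,\mu^s$. Put
$$\mathcal M_s=F_s/(F_s\cap F_{\bar s}^\perp),\qquad\rho_s=\dim\mathcal M_s,\qquad\kappa_s=\dim(F_s\cap F_{\bar s}^\perp).$$
The inclusions $F_s\subset F_{s+1}$ make $\mathcal M$ a chain. The form identifies $\mathcal M_s^*$ with $\mathcal M_{\bar s}$, so $\rho_s=\rho_{\bar s}$.

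On the probability space $(\operatorname{supp}\mu^s,\mu^s)$, let $\mathcal V_s$ be the image of $W$ in $\mathcal M_s$. Let $\mathcal W_s=\mathcal V_{\bar s}$. Condition (i) holds by construction, and (iii) follows from (6.1). Lemma 6.1 gives
$$\sum_s\mathbb E\dim\mathcal V_s\le\frac L2\sum_s\rho_s.\tag{6.3}$$

We also have the following three facts.

- $\kappa_s\le m$ for $s\le n_1/2$, because $F_s\cap F_{\bar s}^\perp$ is then totally isotropic.
- $\kappa_s+\kappa_{\bar s}+\rho_s=\kappa_s+\dim F_{\bar s}\le N$, by nondegeneracy.
- $L\rho_s+\kappa_s=L\dim F_s+(1-L)\kappa_s$ is nondecreasing in $s$.

Let $s_0\ge0$ be the least integer such that $\rho_s\ge q-1$ whenever $s_0\le s\le n_1-s_0$. This range may be empty. If $s_0>0$, then $\rho_{s_0-1}\le q-2$ and $s_0-1\le n_1/2$. Hence $L\rho_s+\kappa_s\le(q-2)L+m$ for all $s<s_0$.

Since $\dim W\le\dim\mathcal V_s+\kappa_s$, (6.3) gives
$$\begin{aligned}\sum_{s\le n_1-s_0}\int\dim W\,d\mu^s&\le\sum_{s<s_0}(L\rho_s+\kappa_s)+\frac12\sum_{s_0\le s\le n_1-s_0}(L\rho_s+\kappa_s+\kappa_{\bar s})\\&\le s_0\big(m+(q-2)L\big)+\Big(\frac{n_1}2-s_0\Big)\big(N-(q-1)(1-L)\big)+O(1).\end{aligned}$$
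Divide by $n$. Let $n\to\infty$ and then $\delta\to0$, along subsequences for which $s_0/n$ converges to some $z\in[0,\frac12]$. The left side tends to
$$\int_0^{1-z}f=\lim\frac1r\sum_{l<(1-z)r}\dim W_l.$$
This proves Proposition 2.2, and with it Theorem 1. ∎

## 7. Sharpness and divergence sets

### Proof of Theorem 2

The examples are Du's [Du], combined with isotropic directions as in [BEH]. We include the verification.

Put $D=d-2m$, $c=d-m-\alpha\in[0,\frac{D+1}2]$ and $\ell=1-\Theta$. In the maximum defining $\Theta$, the first term dominates exactly when $q(D-q)\ge c(q-1)$. Let $q\in[1,D]$ be the largest integer with this property, and put $j=D-q$. Testing the minimum at $q$ and at $q+1$ gives $0\le\ell\le1$ and
$$(q+1)\ell\ge\max(2c-j,\ c).\tag{7.1}$$
We also have
$$1+(q-1)\ell\ge c.\tag{7.2}$$
There are three cases.

- If $\alpha\ge\frac{2d-m}3$, then $c\le D/3$. Every maximum in the definition of $\Theta$ is then at least $\frac12$: use the second term for indices at least $2c$, and the first term otherwise. So $\ell\le\frac12$, and (7.2) follows from (7.1).
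- If $D=3$ and $c>1$, then $q=2$ and $\ell\ge(2c-1)/3\ge c-1$.
- If $D=5$ and $c>5/3$, then $q=3$ and $4\ell\ge2c-2$.

After a rotation, the quadratic form is $2\eta\cdot\zeta+|\xi'|^2+|\xi''|^2$, with $\eta,\zeta\in\mathbb R^m$, $\xi'\in\mathbb R^{q-1}$ and $\xi''\in\mathbb R^j$. Let $P=R^{\ell/2}$, and let $\delta$ be a small constant. Define $\Xi\subset B^{d-1}(0,1)$ and $Y\subset B^d(0,R)$ by
$$\Xi:\quad|\zeta|\le\delta/R,\quad\operatorname{dist}(\xi',P^{-1}\mathbb Z^{q-1})\le\delta/R,\quad|\xi''|\le\delta R^{-1/2};$$
$$Y:\quad|x_\eta|\le\delta,\quad\operatorname{dist}(x',P\mathbb Z^{q-1})\le\delta,\quad|x''|\le R^{1/2},\quad\operatorname{dist}(t,P^2\mathbb Z)\le\delta.$$
On $\Xi\times Y$ the phase lies in $\mathbb Z+O(\delta)$, and $|\Xi||Y|\asymp R^{1-\ell}$.

For $0\le y\le1$, a ball of radius $R^y$ meets $Y$ in measure $\lesssim R^{(d-m)y-\Gamma(y)}$, where
$$\Gamma(y)=(q-1)\min(y,\ell/2)+\min(y,\ell)+j(y-\tfrac12)_+.$$
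The function $\Gamma$ is concave on $[0,\frac12]$ and on $[\frac12,1]$. By (7.1) and (7.2), $\Gamma(y)\ge cy$ at $y=0,\frac12,1$, and hence on all of $[0,1]$.

So the image $\mu$ of $R^{-\alpha}\mathbf 1_Y\,dx$ under dilation by $1/R$ satisfies $\mu(B(x,\rho))\lesssim\rho^\alpha$ for all $\rho>0$. On the other hand,
$$\int|\widehat\mu(R\xi)|^2\,d\sigma\gtrsim|\Xi|\,\|\mu\|^2\asymp R^{\Theta-\alpha}\|\mu\|.$$
Thus $\beta\le\alpha-\Theta$, and Theorem 1 gives equality. ∎

### Proof of Theorem 3

By Frostman's lemma and a Littlewood–Paley decomposition, as in [BBCR], it suffices to show
$$\int|e^{it(x)\Delta}f(x)|^2\,d\mu(x)\lesssim_\delta R^{N-\alpha+\Theta+\delta}\|f\|_2^2.$$
Here $\widehat f$ is supported in $|\xi|\asymp R$, the function $t(x)\in[0,1]$ is measurable, and $\mu$ is a measure on a unit ball with $\mu(B(x,\rho))\le\rho^\alpha$.

Let $\tilde\mu$ be the image of $R^\alpha\mu$ under $x\mapsto(Rx,R^2t(x))$. It satisfies the same ball condition in $\mathbb R^{N+1}$. After rescaling, the left side is $R^{N-\alpha}\|Eg\|_{L^2(\tilde\mu)}^2$ with $\|g\|_2=\|f\|_2$. Here $E$ is the extension operator of a paraboloid, with a smooth cutoff to $|\xi|\asymp1$.

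Let $E_i:L^2\to L^2(\tilde\mu)$ be $E$ restricted to the times $[iR,(i+1)R)$. Theorem 1 gives $\|E_i\|^2\lesssim R^{\Theta+\delta}$. For $|i-i'|\ge C$, nonstationary phase shows that the kernel of $E_iE_{i'}^*$ is $O(R^{-A})$ for every $A$. Almost orthogonality gives the required bound.

The matching lower bounds are known. Lucà and Ponce-Vanegas [LP, Theorem 1] proved that $s_2(\alpha)\ge(4-\alpha)/6$ for $1<\alpha\le2$. Eceizabarrena and Ponce-Vanegas [EP, Theorem 1.1] proved
$$s_4(\alpha)\ge\frac{6-\alpha}4\ \text{ on }[2,3],\qquad s_4(\alpha)\ge\max\Big\{\frac{15-3\alpha}8,\frac{16-3\alpha}{10}\Big\}\ \text{ on }[3,4].$$
These values equal $\frac12(N-\alpha+\Theta_{N+1,0}(\alpha))$. The case $\alpha=N/2$ is in [BBCR]. ∎
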